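# Crystals at positive temperature for a finite-range pair potential in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider identical classical particles in $\mathbb R^3$ interacting through a radial pair potential of finite range. For an explicit class of such potentials we prove that at low positive temperature there is a face-centred cubic Gibbs state, so that translation and rotation symmetry are both spontaneously broken. The model has no reference lattice, and no kind of defect is excluded.

## 1. Introduction

The crystal problem asks whether particles with a short-range, isometry-invariant interaction can form a periodic equilibrium state at positive temperature; see the survey [BL]. To our knowledge this has not been proved for any short-range pair potential. The closest results are the following.

- At zero temperature, crystallization was proved by Theil [Th] in the plane, and by Flatley and Theil [FT] in space with a three-body term.
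- At positive temperature, Merkl and Rolles [MR], Heydenreich, Merkl and Rolles [HMR] and Gaál [Ga] proved orientational order for configurations constrained to be deformed lattices, with at most isolated vacancies. Aumann [Au] allowed general defects, but his estimate is not uniform in the volume.
- Bauerschmidt, Conache, Heydenreich, Merkl and Rolles [BCHMR] and Giuliani and Theil [GT] proved order in the presence of dislocations in three dimensions. Their models have a quadratic elastic energy on a fixed reference space.
- Continuum phase transitions are known for Kac-type and saturated interactions [LMP, HJLP, DR], for specially shaped tiles [BLRW], for hard disks in the hyperbolic plane [BMP], and for radial pair potentials with decaying tails [OA]. These results do not give a periodic state for a radial pair potential.

Let $V$ satisfy:

- **(V1)** $V=+\infty$ on $[0,0.99]$. The restriction of $V$ to $(0.99,\infty)$ extends to a $C^3$ function on $[0.99,\infty)$, and vanishes on $[2.1,\infty)$.
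- **(V2)** $V(1)=-1$ and $V>-1$ elsewhere. Moreover $V\ge0$ on $[1.01,\infty)$, and the zeros of $V$ in $[1.01,2]$ are exactly $\sqrt2,\sqrt3,2$.
- **(V3)** $V''>0$ at $1,\sqrt2,\sqrt3,2$.

Gibbs measures are the solutions of the DLR equations at inverse temperature $\beta$ for
$$H(\omega)=\sum_{\{z,z'\}\subset\omega}V(|z-z'|)-\mu|\omega|.$$
Let $\Lambda=\{n\in\mathbb Z^3:n_1+n_2+n_3\text{ even}\}/\sqrt2$ be the face-centred cubic lattice.

**Theorem.** *Assume (V1)–(V3). For every sufficiently small $\varepsilon>0$ there are $c,\delta_0>0$ with the following property. If $\mu=-6+\delta$ and $\beta^{-1/2}\le\delta\le\delta_0$, then there are a number $a=1+O(\sqrt\delta)$ and a Gibbs measure $P$ such that:*

1. *for every $x\in a\Lambda$, with probability at least $1-e^{-c\beta}$ there is a particle within distance $2\varepsilon$ of $x$;*
2. *the isometries of $\mathbb R^3$ that preserve $P$ are exactly those that preserve $a\Lambda$.*

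For very negative $\mu$ the Gibbs measure is unique [Ru], hence isometry invariant. So these systems have a fluid–solid transition. In the plane, translation symmetry cannot be broken [Ri]. The theorem does not cover hard spheres or the Lennard-Jones potential.

**Method.** Phonons are massless, so comparing a defective crystal with a perfect one produces a small error on every length scale. For an isolated defect our bounds on these errors add up to more than its energy. We therefore run a Markov process that repairs isolated clusters of defects, one scale after another. It changes the Hamiltonian by a penalty on repairable clusters and by a tiny smooth interaction. With the penalties, every defect pays on every scale, and we obtain a Peierls estimate (Section 5). This estimate shows that repairs on the next scale are very rare, which closes the induction (Section 6). The process ends in a perfect crystal and leaves most of space untouched.

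The repair step is in the spirit of Balaban's large-field operation [Ba], and the counting over scales is in the spirit of Fröhlich and Spencer [FS]. We also use the coupling of Funaki and Spohn [FuS], displacement convexity [Mc, CE], and, as in [HMR], geometric rigidity [FJM].

## 2. Notation and the energy

We choose, in this order, a large integer $j_0$, a small $\eta$, a small $\varepsilon$ and a small $\delta_0$. *Absolute* constants depend only on $V$. The constants $c_0,C_0$ may also depend on $j_0$. Other constants, including those in $\lesssim$, may also depend on $\eta$ and $\varepsilon$. No constant depends on $\delta$, $\beta$ or a scale index. Put
$$T=1/\beta\le\delta^2,\qquad \tau=\delta^{1/6},\qquad j_1=\lceil\log_2(1/\delta)\rceil,\qquad \lambda=j_1^{-10},$$
$$\rho_k=2^k,\qquad L_k=k^22^k,\qquad \ell_k=k^{20},\qquad \varepsilon_k=\tfrac{\varepsilon}{100}\big(1-\tfrac1k\big),\qquad E_k=\lambda k^9 .$$
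Note that $\tau/\lambda\to0$ as $\delta\to0$, and that $\beta\lambda\ge\beta^{0.9}$.

The lattice $\Lambda$ has volume $v=1/\sqrt2$ per site and covering radius less than $0.71$. Let $\mathbb G$ be its isometry group. A *bond* is a pair $(x,x+b)$ with $0<|b|\le2$. Take a basis of $\Lambda$ of unit vectors with $b_1\cdot b_2=b_2\cdot b_3=-\frac12$ and $b_1\cdot b_3=0$. All edges of the standard (Kuhn) triangulation in this basis are bonds. A *cell of size $M$* is a lattice translate of $\{\sum n_ib_i:|n_i|\le M\}$. A *rigid field* is a map $b\mapsto t+s\wedge b$.

Write $H=\sum_z e_z-\delta|\omega|$, where $e_z=6+\frac12\sum_{z'\ne z}V(|z-z'|)$.

**Lemma 1.** *Always $e_z\ge0$. For $R\ge100$ there is $c(R)>0$ such that, if $s\le1$ and $\sum_{z'\in B(z,2R)}e_{z'}\le c(R)s^2$, then some congruent copy of $\Lambda$ has a particle within $s$ of each of its sites in $B(z,R+2)$.*

*Proof.* Two particles within $1.01$ of $z$ subtend an angle larger than $58^\circ$ at $z$. Among 13 points on a sphere, two subtend less than $57.2^\circ$ [MT]. So there are at most 12 such particles, and $e_z\ge0$.

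Suppose that $e$ vanishes at $z$ and at these neighbours. Then there are 12 neighbours at distance 1, with mutual distances in $\{1,\sqrt2,\sqrt3,2\}$. After scaling by $\sqrt2$ they are roots of an even lattice of rank at most 3. The only simply laced root system of rank at most 3 with at least 12 roots is $A_3$. So the neighbours are those of a copy of $\Lambda$. Adjacent particles of this kind share a regular tetrahedron, and hence define the same copy.

By compactness, small energy in $B(z,2R)$ forces the particles in $B(z,1.5R)$ to be close to a copy of $\Lambda$. There $e_z$ is half the sum of the nonnegative bond energies $V(|z-z'|)-V(|b|)$. By (V3) and the infinitesimal rigidity of the triangulation, these control the squared distance to a congruent copy. ∎

For vectors $u$ labelled by $\Lambda$, let $\bar u_k(x)$ be the average of $u_{x+b}$ over $|b|\le\ell_k$, and put
$$\Delta_ku(x)=u_x-\bar u_k(x),\qquad \mathrm{wall}_k=k^{20}\big(|\Delta_ku(x)|-\varepsilon_k\big)_+^3 .$$
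A wall is convex. Since $\Delta_k$ annihilates affine functions, a wall has the same value on positions as on displacements, and it is isometry invariant.

Particles will carry marks $m(z)\in\{j_0+1,j_0+2,\dots,\infty\}$. The integral $\int d\omega$ means $\sum_n\frac1{n!}\int dz_1\cdots dz_n$ together with the sum over marks. For a function of marked hard-core configurations put
$$\|F\|=\sup|F|+\sup|\partial F|+\tfrac12\sup|\partial^2F|,$$
where the suprema also range over all partial derivatives in particle coordinates. This norm is submultiplicative.

In Sections 3–5 we fix $j\ge j_1$ and functions $F_k(z,\omega)$, for $z\in\omega$ and $j_0<k\le j$, with the following property. They are constructed in Section 6.

**(F)** $F_k$ is isometry invariant, depends only on the particles within $\rho_k/2$ of $z$, does not distinguish marks $\ge k$ from $\infty$, and satisfies $\|F_k\|\le TL_k^{-100}$.

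## 3. Convex lattice models

A *lattice model* lives on a finite set of sites, locally identified with $\Lambda$ by charts that differ by elements of $\mathbb G$. Its variables $u_x\in\mathbb R^3$ transform as vectors and satisfy $|u_x|\le\eta$. Fix $a$ with $|a-1|\le\delta^{1/3}$. The energy $W$ is a sum of terms of the following kinds.

- Bond terms $\frac12[V(|ab+u_{x+b}-u_x|)-V(|b|)]$.
- The terms $\mathrm{wall}_k$ and $F_k$ at $x$, with weights in $[0,1]$. They are evaluated on particles at $ab+u_{x+b}$, $|b|\le\rho_k$, with all marks $\infty$.
- *Pins* $|\Pi_{k,x}u-\xi|^2$ with nonnegative weights. Here $\Pi_{k,x}$ is $\rho_k^{-1}$ times the $\ell^2$ projection onto rigid fields on the lattice ball $B(x,\rho_k)$. Unless stated otherwise, $\xi=0$.

The probability measure has density proportional to $e^{-\beta W}$. Let $w_{k,x}$ be the sum of the bond terms at $x$ and of $\mathrm{wall}_l+F_l$ at $x$ over $j_0<l\le k$.

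We call a model *admissible at scale $\rho_x\ge\rho_{j_0}$* if the following hold with absolute constants.

- Its sites and bonds are covered, with bounded overlap, by cells whose size is comparable to $\rho_x$ throughout the cell.
- Each of these cells has all its bonds, and contains pins of total weight comparable to 1. Pins at $x$ have radius comparable to $\rho_x$, and their total weight in a ball of that radius is bounded.
- Walls and terms $F_k$ at $x$ have $\rho_k\le2\rho_x$, and all bonds near their supports are present.

Write $\nabla$ for differences along bonds, and put
$$\nu_x(h)=|\nabla h(x)|^2+\rho_x^{-2}|h_x|^2,\qquad \mathcal Q(h)=\sum_{\text{bonds}}\big((h_{x+b}-h_x)\cdot b\big)^2 .$$
The constants in the next two lemmas are absolute.

**Lemma 2.** *On a cell $K$ of size $M$ there is, for every $h$, a rigid field $r$ with*
$$\sum_K\big(|\nabla(h-r)|^2+M^{-2}|h-r|^2\big)\le C\mathcal Q_K(h).$$
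*Hence $\sum_K(|\nabla h|^2+M^{-2}|h|^2)\le C(\mathcal Q_K(h)+|\Pi h|^2)$ for any pin $\Pi$ inside $K$ of radius comparable to $M$.*

*Proof.* Interpolate $h$ affinely on the triangulation. The six edge terms of a simplex determine the symmetric gradient on it. Apply the Korn and Poincaré inequalities on the rescaled cell. For the second claim, a rigid field on $K$ is controlled by its restriction to the ball of the pin. ∎

**Lemma 3.** *There is $\alpha>0$ with the following property. Let $\mathcal A$ be an average of Hessians of an admissible energy. Let $\varphi>0$ satisfy $|\nabla\varphi|\le\alpha\varphi/\rho_x$ and $|\nabla^2\varphi|\le\varphi/\rho_x^2$. Then*
$$\langle\varphi^2h,\mathcal Ah\rangle\ge c\sum_x\varphi_x^2\nu_x(h).$$

*Proof.* The Hessian of a bond is a positive multiple of $b\otimes b$, up to $O(\eta)$. Freezing $\varphi$ in a bond or a pin costs $O(\alpha)\sum\varphi^2\nu$. So by Lemma 2 the bonds and pins give the stated bound. By (F) and translation invariance, the terms $F_k$ contribute $O(T)\sum\varphi^2\nu$.

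A wall has a nonnegative Hessian. By Cauchy–Schwarz it contributes at least
$$-Ck^{20}\varphi_x^{-2}\,\big|\Delta_k((\varphi^2-\varphi_x^2)h)(x)\big|^2.$$
Because the averaging ball is symmetric,
$$|\Delta_k((\varphi^2-\varphi_x^2)h)(x)|\le C\varphi_x^2\ell_k^2\rho_x^{-1}\Big(\max_{B(x,2\ell_k)}|\nabla h|+\rho_x^{-1}|h_x|\Big).$$
The total error from walls is therefore at most $C\sum_x(\log\rho_x)^C\rho_x^{-2}\varphi_x^2\nu_x$. This is negligible for large $j_0$. ∎

The *bulk model* of level $k>j_0$ lives on a torus $\Lambda/\sqrt2N\mathbb Z^3$ with $N\ge10L_k$. Its energy is
$$W_k=\sum_x\big(w_{k,x}+\rho_k^{-3}|\Pi_{k,x}u|^2\big).$$
We also put $W_{j_0}=\sum|u_x|^2$. Lemma 3 remains true for convex combinations of an admissible energy with $W_{j_0}$, and we count these as admissible.

**Lemma 4.** *Consider a convex combination of $W_k$ and $W_{k+1}$. The variables $u_x$, $\ell_l^{1/2}\bar u_l(x)$ for $l\le k+20$, and $\Pi_{l,x}u$ for $|l-k|\le20$ are centred and sub-Gaussian with variance $\lesssim T$. For $j_0<l\le k+1$,*
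$$P\big(|\Delta_lu(x)|>\varepsilon_l\big)\lesssim e^{-c\beta l^{14}}.$$

*Proof.* The means vanish by inversion symmetry. By the three-dimensional Sobolev inequality on balls of radius comparable to $\rho_k$, each of these linear functionals is bounded by $C(\sum\nu)^{1/2}$. Lemma 3 with $\varphi=1$ and the Brascamp–Lieb variance bound [BrL], applied to exponential tilts, give the first claim.

Let $j_0<l\le k$, and remove the single term $\mathrm{wall}_l$ at $x$. The model stays admissible and symmetric about $x$, so in it $|\Delta_lu(x)|\le\varepsilon_l$ with probability at least $\frac12$. Restoring the wall gives
$$P(|\Delta_lu(x)|>\varepsilon_l+s)\le2e^{-\beta l^{20}s^3}.$$
Take $s=(\varepsilon_{l+1}-\varepsilon_l)/2$, and combine this with the tail bound for $\bar u_{l+1}-\bar u_l$. This proves the second claim for $l+1$. For $l=j_0+1$ it follows from the first claim. ∎

**Lemma 5 (comparison).** *Let $u,u'$ be random fields near a finite set $X\subset\Lambda$. Suppose that, given all other variables, their densities on $X$ are proportional to $e^{-\beta W}\prod\vartheta(u_x)$ and $e^{-\beta W'}\prod\vartheta(u'_x)$. Here $\vartheta$ is log-concave and supported in $|u|\le\eta$, and $W,W'$ are admissible near $X$ at a scale comparable to $\rho=\rho_k$. Assume one of the following.*

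- *$W=W'$ near $X$. In this case put $S=0$.*
- *The field $u'$ has the bulk law of level $k>j_0$, and $W$ differs from $W_k$ only in its pins (with $\xi=0$) and in walls and terms $F_l$ with $|l-k|\le1$. In this case put $S=T$.*

*Then there is a coupling such that, for all $x_1$ at distance at least $r\ge10\rho$ from the complement of $X$,*
$$E\sum_{B(x_1,\rho)}\nu(u-u')\lesssim S+r^Ce^{-cr/\rho}\sup_{x\text{ near }X}E\big(|u_x|^2+|u'_x|^2\big).$$

*Proof.* Put $h=u-u'$. There is a coupling with
$$E\big[(\partial_xW(u)-\partial_xW'(u'))\cdot h_x\big]\le0\qquad(x\in X).\tag{1}$$
To construct it, start from independent equilibrium samples, and run the two Langevin dynamics on $X$ with the same Brownian motions. Average the joint law, and $\frac d{dt}E|h_x|^2$, over a long time. The single-site convex potentials contribute with the favourable sign. For singular $\vartheta$, approximate $-\log\vartheta$ by smooth convex functions and take a weak limit.

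Multiply (1) by $\varphi_x^2$, where $\varphi_x=\exp(-\alpha'\sqrt{1+|x-x_1|^2/\rho^2})$ with $\alpha'$ small, and sum. Write
$$\nabla W(u)-\nabla W'(u')=\mathcal Ah+\nabla(W-W')(u').$$
Replacing $h$ by $h1_X$ produces the exponentially small term, and Lemma 3 then bounds the first part from below.

In the second part use Cauchy–Schwarz. By Lemma 4 and $\sum\varphi^2\lesssim\rho^3$, the $\varphi^2$-weighted pin energy of $u'$ has mean $\lesssim T$. By Lemma 4 and (F), the remaining forces have mean square $\lesssim T\rho^{-10}$ per site. ∎

Let $N_k$ be the power of two in $[10^4L_k,2\cdot10^4L_k)$. Let $f_k^N(a)$ be the free energy $-T\log\int e^{-\beta W_k}du$ per site. For $k>j_0$ define the pressure and the lattice constant by
$$p_k=\max_{|a-1|\le\delta^{1/3}}\frac{\delta-f_k^{N_k}(a)}{va^3},\qquad a_k=\text{the maximizer}.$$

**Lemma 6.** *We have $p_k\asymp\delta$ and $a_k=1+O(\sqrt\delta)$. For $j_0<k\le j$ and $N=N_j$,*
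$$|f_k^N-f_j^N|\lesssim T\rho_k^{-3},\qquad|\partial_a(f_k^N-f_j^N)|\lesssim\delta\rho_k^{-3/2},\qquad|a_k-a_j|\lesssim\sqrt\delta\,\rho_k^{-3/2}.$$
*At $a=a_j$,*
$$f_j^N-\delta=-p_jva^3,\qquad \tfrac a3\,\partial_af_j^N=-p_jva^3.\tag{2}$$

*Proof.* The energy $W_k$ is jointly convex in $(a,u)$, and uniformly convex in $a$ per site. This follows as in Lemma 3, because the mixed terms of $\mathcal Q$ telescope on the torus. By Prékopa's theorem $\partial_a^2f\ge c$, and differentiating twice gives $\partial_a^2f\le C$.

By symmetry $u=0$ minimizes $W_k$, so $f\ge c(a-1)^2-CT$. Restricting to $|u_x|\le T$ gives $f(1)\le CT\log\beta\le\delta/2$. This proves the first sentence and (2).

Along the segment from $W_k$ to $W_{k+1}$, the derivative of the free energy is the mean of $W_{k+1}-W_k$. By Lemma 4 this is $O(T\rho_k^{-3})$ per site. Summing over levels gives the first bound. The second follows by interpolation, since second derivatives in $a$ are bounded.

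Now use the same formula along $W_{j_0},W_{j_0+1},\dots,W_k$ on the two tori $N_k$ and $N_j$. Lemma 5 with $S=0$ and $r=L_k$ gives $|f_k^{N_k}-f_k^{N_j}|\lesssim\sqrt T\,L_k^{-10}$. So $|f_k^{N_k}-f_j^{N_j}|\lesssim\delta\rho_k^{-3}$, and the same bound holds for $|p_k-p_j|$. The function $f_k^{N_k}-\delta+p_kva^3$ is nonnegative and uniformly convex, and vanishes at $a_k$. This gives the last bound. ∎

## 4. Marks and repair operations

A particle $z$ is *$k$-flat* if some congruent copy of $a_k\Lambda$ has a particle within $\varepsilon$ of each of its sites in $B(z,L_k)$. By the hard core, there are then no other particles in $B(z,L_k-1)$. The labelling by $\Lambda$ is unique up to $\mathbb G$, so $\mathrm{wall}_k$ at $z$ is defined. Put
$$s_k(z)=1\{z\text{ is $k$-flat}\}\,e^{-\beta\,\mathrm{wall}_k}.$$
Test each particle at levels $j_0+1,\dots,j$ in turn, letting it pass level $k$ with probability $s_k(z)$. Its mark is the first level at which it fails, or $\infty$ if it never fails. Given the positions, the marks have probability
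$$\mathsf M_j=\prod_z\Big[(1-s_{m(z)}(z))\prod_{j_0<k<m(z),\ k\le j}s_k(z)\Big],\qquad s_\infty:=0 .$$

We now define the operations of stage $i$, for $j_1\le i\le j$. In this definition and in Lemma 7 write $L=L_i$ and $\rho=\rho_i$.

Fix a smooth, radial, log-concave $\vartheta$ that equals 1 for $|u|\le\varepsilon/4$ and is positive exactly for $|u|<\varepsilon/2$. Let $g$ be an isometry. If a particle $z_b$ lies within $\varepsilon/2$ of $g(a_ib)$, put
$$u_b=g^{-1}z_b-a_ib,\qquad \vartheta_b=\vartheta(u_b)\,1\{m(z_b)>i\}.$$
Otherwise put $\vartheta_b=0$. The *shell* is the set of $b$ with $10L\le|b|\le90L$.

Let $\Pi u$ be the list of the $\Pi_{i,b}u$ with $b\in\rho\Lambda$ and $11L\le|b|\le89L$. It lies in a Euclidean space of dimension $\lesssim i^6$. On this space let $\mathfrak n(\xi)$ be the probability density proportional to $e^{-\beta|\xi|^2}$. Let $\mathcal Y_i$ be the set of $\xi$ for which some field $w$ supported in $|b|\le100L$ satisfies
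$$\sum\big(|\nabla w|^2+\rho^2|\nabla^2w|^2\big)+|\Pi w-\xi|^2\le E_i.\tag{3}$$

An *operation* is a pair $o=(g,\xi)$ with $\xi\in\mathcal Y_i$. Its region $R_o$ is the union of the Voronoi cells of the sites $g(a_ib)$ with $|b|\le50L$. Define
$$B_o=\mathfrak n(\Pi u-\xi)\prod_{\text{shell}}\vartheta_b\cdot1\{\text{some particle in }R_o\text{ has mark}\le i\},$$
$$\chi_o=\mathfrak n(\Pi u-\xi)\prod_{|b|\le90L}\vartheta_b .$$
Thus $B_o$ detects a defect inside a good shell, and $\chi_o$ detects the same shell with a perfect filling. Both are smooth in the positions, since on their supports no particle is near $\partial R_o$. We integrate over operations with the measure $do=L^3E_i^{-2}\,dg\,d\xi$, where $dg$ is Haar measure.

**Lemma 7.** *For every configuration and every point $y$, the stage $i$ operations satisfy $\int_{g(0)\in B(y,L)}B_o\,do\lesssim E_i$.*

*Proof.* There are $\lesssim L^3$ possible labellings of the shell by particles. Fix one. The $\xi$-integral is at most the probability that $\Pi u$ plus a noise with density $\mathfrak n$ lies in $\mathcal Y_i$. Fix the noise.

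By Poincaré's inequality $|\xi|^2\lesssim i^4E_i$ on $\mathcal Y_i$. Suppose two contributing isometries differ by $d$ in supremum norm on the shell. Comparing the means of $u$ over the pin balls shows that their values of $\Pi u$ differ by $\gtrsim\rho i^6d^2$ in squared norm. Hence $d^2\lesssim E_i/L$. So the contributing isometries have Haar measure $\lesssim E_i^3L^{-6}$. ∎

Let $\mathrm{Pen}_i=\int B_o\,do$, integrated over all operations of stage $i$. Define the weight
$$\Xi_j^\circ=\mathsf M_j\exp\Big(-\beta\Big[H+\sum_{k\le j}\sum_zF_k(z,\omega)+\sum_{j_1\le i\le j-12}\mathrm{Pen}_i\Big]\Big)$$
and the torus $\mathbb T_j=\mathbb R^3/\sqrt2a_jN_j\mathbb Z^3$.

**Proposition 8 (Peierls estimate).** *On $\mathbb T_j$,*
$$\int\Xi_j^\circ\,1\{\text{some mark is finite}\}\,d\omega\le\exp\big(\beta[p_j|\mathbb T_j|-cjE_j]\big).$$

We prove this in Section 5. First we derive the consequence that drives the induction. In the rest of this section $L=L_j$.

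Let $\xi\in\mathcal Y_j$. Consider configurations on $\mathbb T_j$ with one particle at $a_jb+u_b$ for each lattice site $b$, and with all marks $\infty$. Give them the weight $\Xi^\circ_j\,e^{-\beta|\Pi u-\xi|^2}\prod_b\vartheta(u_b)$, and let $Z_\xi$ be its total mass.

**Lemma 9.** $Z_\xi\ge\exp(\beta[p_j|\mathbb T_j|-CE_j])$.

*Proof.* By Lemma 6 all particles are flat at all levels. So $\Xi^\circ_j=e^{-\beta(\widehat W-\delta|\omega|)}$, where $\widehat W=\sum_xw_{j,x}\le W_j$.

Take $w$ as in (3). Agmon's inequality gives $\|w\|_\infty^2\lesssim\|\nabla w\|_2\|\nabla^2w\|_2\le E_j/\rho_j$, so $|w|\le\varepsilon/8$. By Lemma 4, the event $\max|u_x|\le\varepsilon/8$ has probability at least $\frac12$ in the bulk model $W_j$.

Substitute $u+w$ for $u$ in $Z_\xi$, restrict to this event, and apply Jensen's inequality under the conditioned bulk law. The term $\nabla\widehat W(u)\cdot w$ has mean zero by inversion symmetry. The second-order term is $\lesssim\sum(|\nabla w|^2+j^C|\nabla^2w|^2)\lesssim E_j$. Finally, $E|\Pi(u+w)-\xi|^2\lesssim Tj^6+E_j\lesssim E_j$. Now use (2). ∎

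For an operation $o$ of stage $j$ and a weight $\Xi$, put
$$A_o[\Xi]=\frac{\int\Xi B_o\,d\omega_{R_o}}{\int\Xi\chi_o\,d\omega_{R_o}} .$$
Factors that do not depend on the configuration in $R_o$ are cancelled. The ratio is a function of the outside configuration, defined when $\vartheta_b>0$ for all shell sites outside $R_o$.

**Proposition 10.** *Uniformly in the outside configuration, $A_o[\Xi_j^\circ]\le e^{-c\beta jE_j}$.*

*Proof.* Take $g=\mathrm{id}$. Let $q$ be the same ratio with only the Voronoi cells $|b|\le25L$ integrated out.

Particles with $12L\le|b|\le88L$ are automatically flat. The penalties in $\Xi_j^\circ$ involve only particles within $L/10$ of a finite mark. Hence $q$ depends only on $\sigma=(u_b)_{25L<|b|\le27L}$, and $T\log q$ is $L^C$-Lipschitz.

Let $\sigma$ have the law proportional to $\Xi_j^\circ B_o$, given the outside configuration. Then $1/A_o=E[1/q(\sigma)]$. Let $\sigma'$ have the torus law defined before Lemma 9. The quantity $Z_\xi\,Eq(\sigma')$ is at most the integral in Proposition 8. So $Eq(\sigma')\le e^{-\beta(cj-C)E_j}$.

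On $X=\{15L\le|b|\le45L\}$ the two laws have the same admissible conditional energy, with the pins supplied by $\mathfrak n$. Lemma 5 couples them so that $E|\sigma-\sigma'|^2\lesssim L^Ce^{-cj^2}$. By Markov's inequality, $q(\sigma)\le4e^{\beta/L}Eq(\sigma')$ with probability at least $\frac12$. Thus $A_o\le8e^{\beta/L}Eq(\sigma')$. This suffices because $j\ge j_1$ is large. ∎

## 5. Proof of the Peierls estimate

Write $a=a_j$, $p=p_j$, $\mathbb T=\mathbb T_j$ and $f_k=f_k^{N_j}$. We consider configurations with $\Xi_j^\circ>0$ and with some finite mark. A particle with $m(z)>k$, where $j_0<k\le j$, is then $k$-flat. By Lemma 6, the particles of its flat ball are within $2\varepsilon$ of a copy of $a\Lambda$.

### 5.1. Cubes, frames and sectors

The constants $C$ in this subsection are absolute.

A cube of *level* $i$, where $j_0\le i<j$, is a dyadic subcube of $\mathbb T$ of side $8\sqrt2a\rho_i$. It is *clean* if it contains a particle and no particle within $10L_i$ of its centre has mark $\le i+1$. The maximal clean cubes are called *good*. The remaining cubes of level $j_0$ are *bad*, and $|\mathrm{bad}|$ is their total volume.

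Let $n_i$ be the number of good cubes of level $i$, and put $n=\sum n_i$ and $\tilde n=\sum i\,n_i$. For a good cube $Q$ of level $i$ write $\rho_Q=\rho_i$. Two facts will be used repeatedly.

- **(C1)** Every point within $L_i$ of a good cube of level $i>j_0$ lies in a good cube of level $i-1$, $i$ or $i+1$.
- **(C2)** A good cube of level $i<j-1$ is within $11L_{i+1}$ of a particle with mark $\le i+2$.

For (C1), the nearby cubes of level $i-1$ contain particles by flatness, and they are clean because $10L_{i-1}\le5L_i$. The upper bound on the level follows by applying this to the larger cube. For (C2), the parent cube is not clean.

**Frames.** For a good cube $Q$, label the nearby particles by $\Lambda$, giving label 0 to a particle nearest the centre. The labels $|b|\le\rho_Q$ form the *core* of $Q$. Choose an isometry $g$ minimizing $\sum_{\rm core}|z_b-g(ab)|^2$, and round it to a fixed net of mesh $T\rho_Q^{-3}$. Call the result $g_Q$. There are at most $(\beta\rho_Q)^C$ possibilities for it.

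A *sector* is the set of configurations with given good cubes and given frames. Fix a nonempty sector.

Frames of nearby cubes can be aligned: after composing with a unique symmetry of $a\Lambda$, they agree up to $C\varepsilon$ near $Q$. With the frames so aligned, put
$$\theta_Q=\rho_Q^{-1}\max_{Q'}\sup|g_{Q'}^{-1}-g_Q^{-1}|\le C\varepsilon/\rho_Q,\qquad\Theta=\sum_Q\theta_Q^2\rho_Q^3 .$$
Here $Q'$ ranges over the good cubes within $10\rho_Q$ of $Q$, and the supremum is over the ball of radius $100\rho_Q$ about its centre. Let $\Theta_0$ be the part of $\Theta$ coming from level $j_0$.

Take a smooth partition of unity $\phi_Q$ on the union of the good cubes, with $\phi_Q$ supported within $\rho_Q$ of $Q$ and $|\nabla^m\phi_Q|\le C\rho_Q^{-m}$ for $m\le5$. The map $\Phi=\sum\phi_Qg_Q^{-1}$, formed with locally aligned frames, is well defined up to symmetries of $a\Lambda$. It equals $g_Q^{-1}$ around the core of $Q$, and within $2\rho_Q$ of $Q$ it satisfies
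$$|\nabla^m(\Phi-g_Q^{-1})|\le C\theta_Q\rho_Q^{1-m}\qquad(0\le m\le5).\tag{4}$$

**Sites and displacements.** The *sites* are the points $x$ with $\Phi(x)\in a\Lambda$, and $\Phi$ provides their charts. Each site has a particle $z_x$ within $C\varepsilon$. Let $i(x)$ be the level of the cube containing $x$.

For $Q$ of level $>j_0$, let $K_Q$ be the cell of size $200\rho_Q$ centred at the site $g_Q(0)$. Let $G$ be the union of these cells, equipped with the bonds that lie in one of them. The particles $z_x$ with $x\in G$ are called *matched*.

Let $\Psi$ be the local inverse of $\Phi$, with polar decomposition $\nabla\Psi=R(I+S)$. Define $u$ by
$$z_x=x+R_xu_x .$$
This change of variables has Jacobian 1, and $|u_x|\le C\varepsilon$. Let $\Pi_Q$ be the pin on the core of $Q$, and let $\mathrm{pin}(u)=\sum|\Pi_Qu|^2$, summed over the cores contained in $G$. The least-squares condition gives $\mathrm{pin}(u)\le Tn$.

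Up to an isometry, the particles around $z_x$ are at $ab+(u+\zeta_x+J_xu)(x+b)$. In a chart in which $x$ has label 0,
$$\zeta_x(b)=R_x^{-1}(\Psi(ab)-\Psi(0))-ab,\qquad(J_xu)(b)=(R_x^{-1}R_{x+b}-I)u_{x+b}.$$
By (4), for $x\in Q$ and $|b|\le\rho_Q$,
$$\begin{aligned}\zeta_x(b)&=aS_xb+(\text{quadratic in }b)+O(\theta_Q|b|^3\rho_Q^{-2}),\\ R_x^{-1}R_{x+b}-I&=(\text{linear in }b)+O(\theta_Q|b|^2\rho_Q^{-2}).\end{aligned}\tag{5}$$
Here $|S_x|\le C\theta_Q$, and the two terms in parentheses have coefficients $O(\theta_Q/\rho_Q)$.

Let $\mathcal D$ be the sum of $e_z$ over the unmatched particles. Then
$$\#\{\text{unmatched particles}\}\le C_0\varepsilon^{-2}\mathcal D,\qquad\Theta_0\le C_0\mathcal D.\tag{6}$$
Indeed, every unmatched particle and every good cube of level $j_0$ is within $11L_{j_0+1}$ of a particle with mark $m\le j_0+2$. Such a particle is not $m$-flat, or has $|\Delta_mz|>\varepsilon_m$. By Lemma 1 there is energy at least $c_0\varepsilon^2$ within $2L_{j_0+2}$ of it. No particle that close to it is matched.

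### 5.2. The reference model

Put $w_x=w_{i(x),x}$ and
$$W^\sharp=\sum_{x\in G}w_x(u)+\mathrm{pin}(u).$$
This is an admissible model at scale $\rho_{i(x)}$. Let $Z^\sharp$ be its partition function, and write $\|h\|^2=\sum_G\nu_x(h)$. Although $G$ may surround dislocations, this model is locally unstrained, because $\zeta$ and $J$ have been left out.

The first-order effect of the strain is
$$X_x(u)=\nabla w_x(u)\cdot(\zeta_x+J_xu).$$
Let $\|h\|_Q^2$ be the part of $\|h\|^2$ within $2\rho_Q$ of $Q$. With absolute constants,
$$\begin{aligned}\sum_{x\in Q}|\nabla w_x(u)\cdot J_xh|&\le C\eta\,\theta_Q\rho_Q^{3/2}\|h\|_Q,\\ \sum_{x\in Q}|X_x(u+h)-X_x(u)|&\le C\theta_Q\rho_Q^{3/2}\|h\|_Q.\end{aligned}\tag{7}$$
For bonds and for $F_k$ these follow directly from (5) and (F), since bond forces are $O(\eta)$. For walls, (5) gives
$$|\Delta_k\zeta_x|\le C\ell_k^2\theta_Q/\rho_Q,\qquad|\Delta_k(J_xh)|\le C\ell_k^2\theta_Q\rho_Q^{-1}\big(\max|\nabla h|+\rho_Q^{-1}|h_x|\big).$$
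The extra factor $\rho_Q^{-1}$ absorbs all powers of $k$.

For $Q$ of level $i>j_0$ define
$$[u]_Q^2=\max_{x\in Q}\ \max_{k>j_0,\ |k-i|\le20}\Big(\ell_k|\bar u_k(x)|^2+1_{\{i\ge j_0+2\}}|\Pi_{k,x}u|^2\Big),\qquad[u]^2=\sum_Q[u]_Q^2 .$$
By the Sobolev inequality, $[h]^2\le C\|h\|^2$ with $C$ absolute.

**Lemma 11.** *In the reference model,*
$$-T\log Z^\sharp\ge|G|f_j-C\tau n,\qquad E[u]^2\lesssim\tau\tilde n,$$
$$E\sum_xX_x\ge-pva^3\sum_x\operatorname{tr}S_x-C\tau(\Theta+n).$$

*Proof.* For $j_0<k<j$ let
$$W^{(k)}=\sum_xw_{k\wedge i(x),x}+\sum_{i(x)>j_0}\rho_{k\wedge i(x)}^{-3}|\Pi_{k\wedge i(x),x}u|^2,\qquad W^{(j_0)}=\sum_x|u_x|^2 .$$
We interpolate linearly along $W^{(j_0)},\dots,W^{(j-1)},W^\sharp$. All these models are admissible.

*An a priori bound.* In each of them,
$$E|u_x|^2\lesssim\delta^{1/3}L_{i(x)}^5.\tag{8}$$
To see this, integrate by parts to get $E[\partial_yW\cdot u_y]\le3T$, and note that $|\partial_yW(0)|\lesssim\delta^{1/3}$. Apply Lemma 3 with $h=u$ and $\varphi=(1+d^2/L_{i(x)}^2)^{-5}$, where $d^2$ is a smooth version of the squared distance to $x$. This weight is allowed because (C1) gives $\rho_{i(y)}\le Cj_0^{-2}(L_{i(x)}+d(y))$ with $C$ absolute.

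By (8), a site of level at most $j_0+1$ contributes an error $O(\tau)$ to each claim. Around a site of level $i\ge j_0+2$, the ball of radius $L_i/2$ lies in one chart and has levels between $i-1$ and $i+1$. We apply Lemma 5 on this ball. By (8), its boundary term is $\lesssim\tau^2L_i^Ce^{-ci^2}$.

*Free energy.* In the step from $W^{(k-1)}$ to $W^{(k)}$, the derivative of the free energy is a sum of local means.

If $i(x)>k$, the model agrees on the ball with the corresponding bulk interpolation. So the local mean at $x$ equals its bulk value up to $O(\tau L_{i(x)}^{-10})$.

If $i(x)=k\ge j_0+2$, the new wall and the new pin are nonnegative, and $F_k$ is negligible. The removed pin has mean $\lesssim\tau\rho_k^{-3}$, by Lemma 4 and the second case of Lemma 5. So the local mean is at least $f_k-f_{k-1}-C\tau\rho_k^{-3}$.

The last step, to $W^\sharp$, only changes pins and is bounded in the same way. Summing and using Lemma 6 gives the first claim.

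*The seminorm.* In the bulk model of level $i$, Lemma 4 and a union bound give $E[u]_Q^2\lesssim Ti$. Lemma 5 transfers this to $G$ with error $O(\tau)$.

*The linear term.* Let $Q$ have level $i\ge j_0+2$. By (7) and Lemma 5, replacing the reference law by the bulk law of level $i$ changes $E\sum_{x\in Q}X_x$ by $O(\tau\theta_Q\rho_Q^{3/2})$.

In the bulk, the quadratic and linear terms in parentheses in (5) contribute zero, by inversion symmetry about $x$. The remainders contribute $O(\tau\theta_Q\rho_Q^{-2})$ per site, by Lemma 4 and (F).

By cubic symmetry, the mean stress $E\sum_b\partial_{x+b}w_x\otimes b$ is a multiple of the identity, and its trace is $\partial_af_i$. So the term $aS_xb$ contributes $\frac a3\partial_af_i\operatorname{tr}S_x$. By Lemma 6 this equals $-pva^3\operatorname{tr}S_x+O(\delta\theta_Q\rho_Q^{-3/2})$. Sum over $x$, and use $\theta_Q\rho_Q^{3/2}\le\theta_Q^2\rho_Q^3+1$. ∎

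### 5.3. Every defect pays on every scale

This step is deterministic. Let $\mathfrak g$ be the positive measure on $\mathbb T$ with the following masses:

- $e_z$ at each unmatched particle;
- $p$ times Lebesgue measure on the bad cubes;
- $\theta_Q^2\rho_Q^3+[u]_Q^2$ at the centre of each good cube of level $>j_0$;
- at each $x\in G$, the value of $\mathrm{wall}_{i(x)+1}$ at $z_x$, which occurs in $\mathsf M_j$ but not in $w_x$;
- for each operation of stage $i\le j-12$, the mass $B_o\,do$ at the shell point $g(20L_ib_1)$.

For $j_0+3\le i\le j$ put $i'=\max(i-12,j_0+2)$.

**Lemma 12.** *Let $m(z_0)\le i$ and $L=L_i$. Let $D$ be the ball $B(z_0,110L)$ or the annulus $\{2L<|y-z_0|<110L\}$. Suppose that $D$ contains no particle with mark $\le i'$.*

1. *For the ball, $\mathfrak g(D)\ge ci^{10}$.*
2. *For the annulus, $\mathfrak g(D)\ge cE_i$, provided $j_1\le i\le j-12$.*

*Proof.* An annulus without particles contains bad volume $\gtrsim L^3$, and $\delta L^3\ge E_i$ for $i\ge j_1$. So assume that $D$ contains a particle. All its particles are $i'$-flat, so by connectedness the particles fill $D$.

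Let $D'$ be the concentric ball of radius $100L$, or the concentric annulus with radii $5L$ and $100L$. The cubes of level $i'-1$ that meet $D'$ are clean. Since $m(z_0)\le i$, the good cubes meeting $D'$ have levels between $i'-1>j_0$ and $i+3$.

The set $D'$ is simply connected, so $\Phi$ has a single-valued branch on it. Put $\gamma=\mathfrak g(D)$ and $\rho=\rho_i$. The rigidity theorem [FJM] bounds the $L^2$ distance of $\nabla\Phi$ from a single rotation by a constant times its $L^2$ distance from the rotation group. The constant is invariant under scaling of the domain. Together with Poincaré's inequality and (4), it gives an isometry $g$ such that $w_0(b)=g^{-1}\Psi(ab)-ab$ satisfies
$$\begin{aligned}\sum_{D'}\big(L^{-2}|w_0|^2+|\nabla w_0|^2+\rho^2|\nabla^2w_0|^2\big)&\lesssim\gamma,\\ \sup_{D'}\big(|w_0|+L|R-\nabla g|\big)&\lesssim i^C\sqrt{\gamma/\rho}.\end{aligned}\tag{9}$$

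Suppose that $\gamma\le c_*i^{10}$ with $c_*$ small, and put $s=10^{-4}\varepsilon i^{-2}$. Let $\tilde u_b=g^{-1}z_b-ab$. At a site $x$ of $D'$ at distance at least $L/2$ from $\partial D'$, we have:

- $|\tilde u-u|\le s$ nearby, by (9);
- $|\bar u_k(x)|\le s$ for $i'\le k\le i+4$, by the mass $[u]_Q^2$;
- $|\Delta_{i(x)+1}\tilde u(x)|\le\varepsilon_{i(x)+1}+s$, by the mass of the unused wall.

Hence $|\tilde u_x|\le\varepsilon_{i(x)+1}+3s\le\varepsilon/50$. Moreover, for $i(x)+2\le m\le i$,
$$|\Delta_m\tilde u(x)|\le\varepsilon_{i(x)+1}+5s<\varepsilon_m .$$
So, if $x$ is at distance at least $2L$ from $\partial D'$, then $s_m(z_x)=1$ for these $m$. Since $m(z_x)\ge i(x)+2$ by cleanness, and $\mathsf M_j>0$, we get $m(z_x)>i$. For the ball this contradicts $m(z_0)\le i$, which proves part 1.

For part 2 suppose that $\gamma\le c_*E_i$. Compose $g$ with a lattice translation so that $g(0)\in B(z_0,L/2)$. Then perturb it by an isometry that moves the points of $D'$ by at most $(c_*E_i/L)^{1/2}$. The resulting isometries $g'$ have Haar measure $\gtrsim c_*^3E_i^3L^{-3}$.

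For each $g'$, all shell factors $\vartheta_b$ equal 1, by what we have just shown and Lemma 6. Also $z_0\in R_o$. Let $w$ be $g'^{-1}\Psi(ab)-a_ib$, multiplied by a smooth cutoff that equals 1 on the shell and is supported in $9L\le|b|\le91L$. On the shell, the displacement used by the operation is
$$u^o=w+(\nabla g')^{-1}Ru.$$
By (9), the bound $(a-a_i)^2L^3\lesssim\delta i^6$, and the masses $[u]_Q^2$, the left side of (3) at $\xi=\Pi u^o$ is at most $E_i/10$.

A noise with density $\mathfrak n$ has mean square $\lesssim Ti^6\ll E_i$. So $\int B_o\,d\xi\ge\frac12$ for each $g'$. These operations put mass $\gtrsim c_*^3E_i$ in $D$. ∎

**Lemma 13.** $\mathfrak g(\mathbb T)\ge c\lambda(j^{10}+\tilde n)$.

*Proof.* Let $\mathfrak c_i$ be the infimum of $\mathfrak g(B(z,1000L_i))$ over the particles with $m(z)\le i$. For $i\le j_0+2$ we have $\mathfrak c_i\ge c$, by the proof of (6).

Let $i\ge j_0+3$ and $m(z)\le i$. Either part 1 of Lemma 12 applies at $z$, or there is a particle $z_0$ with mark $\le i'$ within $110L_i$ of $z$. Hence $\mathfrak c_i\ge\min(ci^{10},\mathfrak c_{i'})$.

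If $j_1\le i\le j-12$, consider also the annulus about $z_0$. Either it contains another mark $\le i'$, or part 2 applies. Since $1000L_{i-12}\le L_i/4$, the sets involved are disjoint. Therefore
$$\mathfrak c_i\ge\min\big(ci^{10},\ 2\mathfrak c_{i-12},\ \mathfrak c_{i-12}+c\lambda i^9\big).$$
For $i\le j_1$ we have $\lambda i^{10}\le1$. Induction now gives $\mathfrak c_i\ge c\lambda i^{10}$ for all $i\le j$. In particular $\mathfrak g(\mathbb T)\ge c\lambda j^{10}$.

For $i<j-1$, take a maximal $2000L_{i+2}$-separated set of particles with mark $\le i+2$. By (C2),
$$n_i\lesssim i^6\,\mathfrak g(\mathbb T)/(\lambda i^{10}).$$
This also holds for $i=j-1$, since $n_{j-1}\lesssim j^6$. Multiply by $i$ and sum. ∎

### 5.4. The weight of a sector

From $\mathsf M_j$ extract the factors $e^{-\beta\,\mathrm{wall}_k}$ with $k\le i(x)+1$ at the matched particles. The remaining factors sum over the marks to at most 1. Bond energies near matched particles are nonnegative, so we may discard the bonds that are not in $G$. The discarded terms $F_k$, and the chemical potential of the unmatched particles, cost at most $CTn+\mathcal D/2$ by (F) and (6).

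Hence, for $0<c_1\le\frac14$, the total energy is at least
$$\sum_xw_x(u+\zeta_x+J_xu)-\delta|G|+\tfrac14\mathcal D+c_1\big(\mathfrak g(\mathbb T)-p|\mathrm{bad}|-\Theta-[u]^2\big)-CTn.$$
Put $\mathcal F(u)=\sum_xw_x(u+\zeta_x+J_xu)-c_1[u]^2$. By Lemma 13 and (6), the energy is at least
$$\mathcal F(u)-\delta|G|+c_0\Theta_0-c_1\Theta-c_1p|\mathrm{bad}|+cc_1\lambda(j^{10}+\tilde n)-CTn.\tag{10}$$
The unmatched particles lie in cubes of level $j_0$, so integrating over them gives a factor at most $e^{|\mathrm{bad}|+Cn}$. It remains to integrate $e^{-\beta\mathcal F}$ over $\mathcal U=\{|u_x|\le C\varepsilon,\ \mathrm{pin}(u)\le Tn\}$.

**Transport.** Let $u$ have density proportional to $e^{-\beta\mathcal F}$ on $\mathcal U$, and let $u'$ have the reference law. Couple them optimally for the quadratic cost, and put $h=u-u'$.

Let $\mathrm{Ent}(t)=\int\varrho_t\log\varrho_t$, where $\varrho_t$ is the density of $u'+th$. This function is convex [Mc]. The reference law minimizes $EW^\sharp+T\,\mathrm{Ent}$ among laws on the convex set $\{|u_x|\le\eta\}$. Comparing with small $t$ gives
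$$T\big(\mathrm{Ent}(1)-\mathrm{Ent}(0)\big)\ge-E\,\nabla W^\sharp(u')\cdot h.$$
Therefore
$$-T\log\int_{\mathcal U}e^{-\beta\mathcal F}\ge-T\log Z^\sharp+E\big[\mathcal F(u)-W^\sharp(u')-\nabla W^\sharp(u')\cdot h\big].\tag{11}$$

Expand each $w_x$ about $u'$. The second-order remainder of a wall is nonnegative. That of a bond is bounded below using (V3), and that of $F_k$ using (F). The pins give exactly $\mathrm{pin}(h)-\mathrm{pin}(u)$. The remaining first-order terms are $X_x(u')+\nabla w_x(u')\cdot J_xh$. By (7), the bracket in (11) is thus at least
$$c\,\mathcal Q(h+\zeta)+\mathrm{pin}(h)-C(\eta+c_1)(\|h\|^2+\Theta)+\sum_xX_x(u')-[u']^2-Tn,\tag{12}$$
with absolute constants. Here $\mathcal Q(h+\zeta)=\sum_{\rm bonds}((h_{x+b}-h_x+\zeta_x(b))\cdot b)^2$.

**Coercivity.** We claim that, with $C$ absolute,
$$\|h\|^2+\Theta\le C\big(\mathcal Q(h+\zeta)+\mathrm{pin}(h)+\Theta_0\big).\tag{13}$$
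Let $Q$ have level $>j_0$, and put $w(b)=g_Q^{-1}\Psi(ab)-ab$ on $K_Q$. Let $\hat\theta$ be the largest $\theta_{Q'}$ among the cubes near $K_Q$. Then
$$\zeta_x(b)\cdot b=(w(x+b)-w(x))\cdot b+O(\hat\theta^2).$$
By Lemma 2 there is a rigid field $r$ with
$$\rho_Q^{-2}\sum_{K_Q}|h+w-r|^2\le C\big(\mathcal Q_{K_Q}(h+\zeta)+\hat\theta^4\rho_Q^3\big).$$
On the core of $Q$ we have $w=0$, so the pin there controls $r$. On the core of a cube $Q'$ within $10\rho_Q$ we have $w(b)=g_Q^{-1}g_{Q'}(ab)-ab$. This is a rigid field up to $O(\hat\theta^2\rho_Q)$, so the pin on that core controls it. Thus $\theta_Q^2\rho_Q^3$ is bounded by a constant times the right side above plus the nearby pins of $h$.

Sum over $Q$, and absorb the quartic terms using $\hat\theta\le C\varepsilon$. This bounds $\Theta$. Then $\mathcal Q(h)\le2\mathcal Q(h+\zeta)+C\Theta$ and Lemma 2 give (13).

**Volume.** We have $1+\operatorname{tr}S_x=|\det\nabla\Psi|+O(\theta_Q^2)$. The function $(\phi_Q\circ\Psi)|\det\nabla\Psi|$ has fourth derivatives $O(\rho_Q^{-4})$. By Poisson summation, its lattice sum times $va^3$ equals $\int\phi_Q+O(1)$. Summing over the cubes near $G$ gives
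$$va^3\sum_{x\in G}(1+\operatorname{tr}S_x)\le|\mathbb T|-|\mathrm{bad}|+C(\Theta+n).\tag{14}$$

**Conclusion.** Combine (10)–(12) with Lemma 11. By (2), the main terms add up to
$$|G|(f_j-\delta)-pva^3\sum_x\operatorname{tr}S_x=-pva^3\sum_x(1+\operatorname{tr}S_x),$$
which (14) bounds from below. Choose $\eta$ and $c_1$ small in terms of $j_0$. Then (13) and the term $c_0\Theta_0$ absorb all negative multiples of $\|h\|^2$ and $\Theta$. Since $\tau\ll\lambda$ and $T\ll p$, the sector has weight at most
$$\exp\Big(\beta\Big[p|\mathbb T|-\tfrac12p|\mathrm{bad}|-c\lambda(j^{10}+\tilde n)\Big]\Big).$$

The partitions into dyadic cubes with $M$ pieces are encoded by trees, so there are at most $C^M$ of them. For each, there are at most $e^{C\tilde n\log\beta}$ choices of frames. Since $\beta p\gtrsim\sqrt\beta$ and $\beta\lambda\ge\beta^{0.9}$, summing over sectors proves Proposition 8. ∎

## 6. The repair process

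For $j\ge j_1$ and $0\le t\le1$ we construct weights
$$\Xi_{j,t}=\mathsf M_j\exp\Big(-\beta\Big[H+U_{j,t}+\sum_{j_1\le i<j}\mathrm{Pen}_i+t\,\mathrm{Pen}_j\Big]\Big)$$
with $U_{j_1,0}=0$, $U_{j+1,0}=U_{j,1}$ and
$$\partial_tU_{j,t}=-\int\chi_o\,A_o[\Xi_{j,t}]\,do.\tag{15}$$
The integral is over the operations of stage $j$. Functions built at stage $j$ treat marks $>j$ as $\infty$.

The construction applies both to finite configurations in $\mathbb R^3$ and to any cubic torus of side at least $10^4L_j$. In $\mathbb R^3$ it commutes with all isometries. Terms whose diameter is small compared with the torus are the same in both settings.

We write $U=\int U_\gamma\,d\gamma$. Here $\gamma$ ranges over finite rooted trees whose vertices carry operations and times. The *size* $|\gamma|$ is the sum of $i^4$ over the vertices, where $i$ is the stage of the vertex. The *support* $D_\gamma$ is the union of the balls $B(g(0),300L_i)$ over the vertices.

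The support will be connected. The term $U_\gamma$ will depend only on the configuration in $D_\gamma$, and will contain the factor $\chi_o$ of its root. Note that $\operatorname{diam}D_\gamma\le\exp(C|\gamma|^{1/4})$. For a translation-covariant family of terms put
$$\mathcal N_\kappa=\int_{D_\gamma\cap B(0,1)\ne\emptyset}e^{\kappa|\gamma|}\|U_\gamma\|\,d\gamma .$$

**Proposition 14.** *The weights $\Xi_{j,t}$ exist. The terms of $U_{j,0}$ satisfy*
$$\mathcal N_{1+1/j}\le(1-1/j)e^{-\sqrt\beta},\tag{16}$$
*and $A_o[\Xi_{j,t}]\le e^{-c\beta jE_j}$.*

*Proof.* We argue by induction on $j$. Assume (16), and write $L=L_j$.

*The functions $F_k$.* For $k\le j$, let $F_k(z,\omega)$ be the integral of the terms with $\rho_{k-1}/2<\operatorname{diam}D_\gamma\le\rho_k/2$ whose root has $g(0)$ within $\varepsilon$ of $z$. On the support of $\chi_o$ there is exactly one such particle $z$, and the condition is locally constant.

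These terms have $|\gamma|\ge ck^4$, so (16) implies (F). Terms created at stage $j$ or later have diameter larger than $\rho_j$, so these functions never change again. Thus $a_j$, $\mathsf M_j$ and the operations of stage $j$ are defined, and Proposition 10 applies.

*Splitting the interaction.* Let $Y_t$ consist of all other terms of $U_{j,t}$, including those created during stage $j$. The terms of $Y_0$ have $|\gamma|\ge cj^4$. So at $\kappa'=1+1/j-1/(2j^2)$ their norm is at most $e^{-\sqrt\beta-cj^2}$.

Let $\Xi'$ be $\Xi_{j,t}$ without $Y_t$. It differs from $\Xi_j^\circ$ only by the penalties of the last twelve stages. By Lemma 7, those that depend on the configuration in $R_o$ total at most $CE_j$. Proposition 10 therefore gives
$$A_o[\Xi']\le e^{-\beta(cj-C)E_j}\le e^{-c'\beta jE_j}.$$

Let $\langle\cdot\rangle_B$ and $\langle\cdot\rangle_\chi$ denote averages over the configuration in $R_o$, with weights $\Xi'B_o$ and $\Xi'\chi_o$. Every hard-core or flatness condition that involves both inside and outside particles holds automatically. The other factors that involve both have logarithms with norm at most $(\beta L)^C$. Hence both averaging operators have norm at most $(\beta L)^C$ for $\|\cdot\|$, and $\|A_o[\Xi']\|\le(\beta L)^Ce^{-c'\beta jE_j}$. All three objects depend only on the configuration in $B(g(0),300L)$.

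*The expansion.* Let $Y^o$ be the part of $Y_t$ whose supports meet $R_o$. Expanding the exponentials and the denominator gives
$$A_o[\Xi_{j,t}]=A_o[\Xi']\,\frac{\langle e^{-\beta Y^o}\rangle_B}{\langle e^{-\beta Y^o}\rangle_\chi}=A_o[\Xi']\sum_{n\ge0}\mathcal T_n(Y^o,\dots,Y^o),$$
where $\mathcal T_n$ is $n$-linear with norm at most $(\beta L)^{Cn}$.

Define the new terms by recursion on their size. Let $\gamma$ have root $(o,t)$ and subtrees $\gamma_1,\dots,\gamma_n$ that index terms of $Y^o$ at time $t$. Put
$$U_\gamma=-\chi_o\,A_o[\Xi']\,\mathcal T_n(U_{\gamma_1},\dots,U_{\gamma_n}).$$
If the resulting series converges absolutely, it solves (15).

*Convergence.* Let $\mathcal N(t,\kappa)$ be the norm of the terms of $Y_t$ with $|\gamma|\le M$. The integral of $\|\chi_o\|$ over the operations centred in a ball of radius $1000L$ is at most $\exp(Cj^7\log\beta)$. This factor, $e^{2j^4}$ and all fixed powers of $\beta L$ are negligible against $e^{c'\beta jE_j}$, because $\beta jE_j\ge\beta^{0.9}j^{10}$.

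A new support meets $B(0,1)$ either through its root ball or through one of its subtrees $\gamma_l$. In the second case the root is centred in one of at most $|\gamma_l|$ balls of radius $1000L$. Each remaining subtree contributes a factor at most $(\beta L)^C\mathcal N$. So, as long as $(\beta L)^C\mathcal N\le\frac12$,
$$\partial_t\mathcal N\le\epsilon\,(1+\partial_\kappa\mathcal N),\qquad\epsilon=e^{-\beta^{3/4}j}.$$
It follows that
$$\mathcal N(t,\kappa'-\epsilon t)\le e^{-\sqrt\beta-cj^2}+\epsilon t,$$
and this bound preserves the smallness condition. Let $M\to\infty$. Since $\kappa'-\epsilon\ge1+1/(j+1)$, we obtain (16) for $j+1$. Also $\beta|Y^o|\le1$, so $A_o[\Xi_{j,t}]\le e^2A_o[\Xi']$. ∎

## 7. Proof of the theorem

**Coupling to a perfect crystal.** Fix $J>j_1$ and work on $\mathbb T_J$. By (15),
$$\partial_t\Xi_{j,t}=\beta\,\Xi_{j,t}\int(\chi_oA_o-B_o)\,do .$$
This is the forward equation of a jump process with bounded rates. At rate $\beta B_o\,do$, the process replaces the configuration in $R_o$ by a sample from the conditional density proportional to $\Xi_{j,t}\chi_o$. Between stages, test the particles with mark $\infty$ at the next level; this turns $\Xi_{j,1}$ into $\Xi_{j+1,0}$.

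Start from the normalized weight $\Xi_{j_1,0}$. The initial positions $\omega^0$ then have the grand-canonical Gibbs distribution of $H$ on $\mathbb T_J$. The final configuration has law proportional to $\Xi_{J,0}$.

The expected number of jumps whose region meets a given ball of radius 2 is
$$\beta\sum_j\iint E[B_o]\,do\,dt=\beta\sum_j\iint E[\chi_oA_o]\,do\,dt\le\sum_{j\ge j_1}e^{-c\beta(j/j_1)^{10}}\le e^{-c'\beta},\tag{17}$$
where the integrals are over those operations. The last step uses $j_1\le\log\beta$.

On $\mathbb T_J$ we have $\Xi_{J,0}=\Xi_J^\circ\,e^{O(\beta E_J)}$, by Lemma 7 and the bound on $Y_0$. By Proposition 8 and Lemma 9, the final configuration is nonempty and has no finite mark, with probability tending to 1 as $J\to\infty$. In that case all its particles are $J$-flat. So some congruent copy $\mathcal L$ of $a_J\Lambda$ has a particle within $\varepsilon$ of each of its sites in $B(0,L_J-1)$.

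Call a site *vacant* if no particle of $\omega^0$ is within $\varepsilon$ of it. By (17), a given unit ball in $B(0,L_J/2)$ contains a vacant site of $\mathcal L$ with probability at most $e^{-c\beta}+o(1)$.

Translate the pair $(\omega^0,\mathcal L)$ by a uniform vector in $B(0,L_J/4)$, and let $J\to\infty$ along a subsequence. By Lemma 6, $a_J\to a=1+O(\sqrt\delta)$. We obtain a stationary pair $(\omega,\mathcal L)$ in which $\mathcal L$ is a congruent copy of $a\Lambda$ and the vacant sites have intensity at most $Ce^{-c\beta}$. The law of $\omega$ is a Gibbs measure, as is standard for limits of torus measures with a finite-range hard-core potential.

**Fixing the lattice.** Say that a congruent copy of $a\Lambda$ *fits* $\omega$ if, along balls centred at 0, the fraction of its sites with no particle within $2\varepsilon$ has upper limit at most $e^{-c\beta/2}$. By the ergodic theorem and Markov's inequality, with positive probability $\mathcal L$ and all its translates by less than $\varepsilon$ fit $\omega$. In particular, some copy containing a rational point fits.

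Any two copies $\mathcal L,\mathcal L'$ that fit $\omega$ are translates of each other. Indeed, by the hard core, all but a small fraction of the sites of $\mathcal L$ are within $4\varepsilon$ of $\mathcal L'$. So for each $k$ in a short basis of the dual lattice of $\mathcal L'$, the function $e^{ik\cdot x}$ has nonzero mean over $\mathcal L$. Thus $k$ lies in the dual lattice of $\mathcal L$. The two dual lattices have the same covolume, so they coincide.

By the Lusin–Novikov theorem, the existence of a fitting copy through a rational point is therefore a Borel event, and the common orientation is a Borel function on it. Both are unchanged by local modifications of $\omega$, so they are tail measurable.

Gibbs measures are mixtures of tail-trivial Gibbs measures [Pr]. So the event has probability one under some tail-trivial Gibbs measure $P'$. Under $P'$ the orientation is constant. Only countably many candidate copies remain, and for each of them fitting is a tail event. Hence one fixed copy fits $P'$-almost surely. After applying an isometry we may assume that it is $a\Lambda$.

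Average $P'$ over the symmetries of $a\Lambda$ that move the origin by at most $r$, and let $r\to\infty$ along a subsequence. The limit $P$ is a Gibbs measure invariant under all symmetries of $a\Lambda$. By Fatou's lemma it satisfies assertion 1, with $c/2$ in place of $c$.

**The symmetry group.** Let $g$ be an isometry preserving $P$. Take a site of $g(a\Lambda)$ and a nearest site of $a\Lambda$. With positive probability both have a particle within $2\varepsilon$. These particles are less than $0.99$ apart, so they coincide. Hence $g(a\Lambda)$ lies within $4\varepsilon$ of $a\Lambda$.

A subgroup of $\mathbb R^3/a\Lambda$ contained in a ball of radius $8\varepsilon$ is trivial. Applied to the image of $g(a\Lambda)-g(0)$, this shows that the linear part of $g$ preserves $a\Lambda$. Then translation by $g(0)$ preserves $P$, and so do its multiples. The same fact gives $g(0)\in a\Lambda$. This proves assertion 2. ∎
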